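\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.2in,vmargin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\SL}{\mathcal L}
\newcommand{\SA}{\mathcal A}
\newcommand{\SK}{\mathcal K}
\newcommand{\SN}{\mathcal N}
\newcommand{\sB}{\mathsf B}

\begin{document}
\title[Solitons and radiation for the cubic Schr\"odinger equation]{The final state problem and soliton resolution near multi-solitons for the cubic Schr\"odinger equation in three dimensions}
\author{Claude}
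\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic Schr\"odinger equation on $\RR^{3+1}$ in the energy space, without symmetry. We first solve the final state problem in the presence of solitons. Given any number of ground state solitons with distinct velocities, and any free wave of finite energy, however large, there is a solution asymptotic to their sum, up to modulation of the phases and positions. If the free wave decays faster, the phases and positions can be prescribed too.

We then characterize such solutions by a condition in $L^3$, and show that their behaviour is stable: a solution that is bounded in $H^1$, and at one time is close enough to such a sum, resolves into solitons and radiation. In particular, resolution of this kind along one sequence of times implies it for all times. The proofs rest on an estimate for the linearized equation, whose potentials are of three-body type and follow trajectories that need not be asymptotic to straight lines.
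\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Introduction}
This article concerns the interaction of solitons and radiation for the equation
\begin{equation}\label{nls}
(D_t+\Delta)u=|u|^2u,\qquad (x,t)\in\RR^3\times\RR,
\end{equation}
where $D_t=-i\partial_t$ and $\Delta$ is the positive Laplacian. Solutions are always continuous in time with values in $H^1(\RR^3)$. We write $U(t)=e^{-it\Delta}$.

The final state problem asks for a solution with prescribed asymptotics as $t\to\infty$. Gell-Redman, Gomes and Hassell \cite{GGH} solved it for linear operators that are free outside a compact set of spacetime, and identified the solutions that arise. They proposed an extension to focusing equations, where the final state contains solitons as well as a free wave, and noted that it would need a linear theory for potentials of three-body type. We carry out this extension for \eqref{nls} and its ground states.

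For $\omega>0$ let $Q_\omega$ be the positive radial decaying solution of $(\Delta+\omega)Q_\omega=Q_\omega^3$. For $p=(\omega,\xi,\theta,y)\in(0,\infty)\times\RR^3\times\RR\times\RR^3$ put
$$
R(p)(x)=e^{i(\theta+\xi\cdot(x-y))}Q_\omega(x-y),\qquad X(p)=(0,\,0,\,\omega+|\xi|^2,\,2\xi).
$$
If $\dot p=X(p)$, then $R(p(t))$ solves \eqref{nls}. We call it a \emph{soliton}; its velocity is $2\xi$.

\begin{defn}
Let $N\ge0$, $u_+\in H^1$ and $(\omega_j,\xi_j)\in(0,\infty)\times\RR^3$, $1\le j\le N$. A solution $u$ on $[T,\infty)$ has the \emph{final state} $(u_+;(\omega_j,\xi_j)_{j=1}^N)$ if there are $C^1$ functions $\theta_j(t)$, $y_j(t)$ such that, as $t\to\infty$,
$$
\Big\|u(t)-U(t)u_+-\sum_{j=1}^NR\big(\omega_j,\xi_j,\theta_j(t),y_j(t)\big)\Big\|_{H^1}\to0,
$$
$\dot\theta_j\to\omega_j+|\xi_j|^2$, $\dot y_j\to2\xi_j$, and $|y_j-y_k|\to\infty$ for $j\ne k$. The final state is \emph{separating} if the $\xi_j$ are distinct.
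\end{defn}

The soliton resolution conjecture predicts asymptotics of this type for bounded solutions, with excited states allowed as well. Our first main result is its converse for ground states.

\begin{theorem}\label{thm:final}
\emph{(i)} Every separating final state is the final state of a solution of \eqref{nls} on some interval $[T_0,\infty)$.

\emph{(ii)} Let $u_+\in H^1\cap W^{1,1}$, and let $R_1(t),\dots,R_N(t)$ be solitons with distinct velocities. Then there is a solution on some interval $[T_0,\infty)$ with
$$
\Big\|u(t)-U(t)u_+-\sum_jR_j(t)\Big\|_{H^1}=O(t^{-1/2}).
$$
\end{theorem}

There is no smallness condition on $u_+$, and its Fourier transform need not vanish near the $\xi_j$. The relative velocities need not be large. In the notation of \cite{GGH} the outgoing data is $f_+=\widehat{u_+}$, and part (ii) covers every $f_+\in\mathcal W^3(\RR^3)$.

The second result identifies the solutions that behave in this way. Let $\SK_A$ be the set of $(\omega,\xi)$ with $A^{-1}\le\omega\le A$ and $|\xi|\le A$.

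\begin{theorem}\label{thm:char}
Given $N$ and $A$, there are $\eta,D>0$ with the following property. Let $u$ be a solution on $[T,\infty)$. Suppose there are continuous paths $p_j(t)$, with $(\omega_j,\xi_j)\in\SK_A$ and $|y_j-y_k|\ge D\log t$ for $j\neq k$, such that
$$
\Big\|u(t)-\sum_{j=1}^NR(p_j(t))\Big\|_{L^3}\le\eta\qquad\text{for all large }t.
$$
Then $u$ has a final state with $N$ solitons.
\end{theorem}

Conversely, every solution with a separating final state satisfies this hypothesis for some $A$.

Our third result needs information at one time only. For an interval $I$ put
$$
\|v\|_{S(I)}=\|v\|_{L^2(I;W^{1,6})}+\|v\|_{L^\infty(I;L^3)}.
$$
Fix $(\bar\omega_j,\bar\xi_j)_{j=1}^N$ with the $\bar\xi_j$ distinct. We say that $u_0\in H^1$ is \emph{$\delta$-close} to this family if
\begin{equation}\label{close}
\begin{gathered}
u_0=\sum_jR(\bar p_j)+\ep_0,\qquad \bar p_j=(\bar\omega_j,\bar\xi_j,\bar\theta_j,\bar y_j),\qquad \|U(t)\ep_0\|_{S([0,\infty))}\le\delta,\\
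|\bar y_j-\bar y_k|\ge\delta^{-1},\qquad(\bar y_j-\bar y_k)\cdot(\bar\xi_j-\bar\xi_k)\ge0\qquad(j\ne k)
\end{gathered}
\end{equation}
for some $\bar\theta_j,\bar y_j$. The condition on $\ep_0$ allows any perturbation that is small in $H^1$. It also allows any free wave at a late enough time. Let $Y^+(p)$ denote the unstable mode of the soliton, defined in Section~\ref{sec:lin}.

\begin{theorem}\label{thm:stable}
\emph{(i)} For every $B>0$ there is $\delta>0$ such that the following holds. If $u$ is a solution on $[0,\infty)$, $\sup_t\|u(t)\|_{H^1}\le B$, and $u(0)$ is $\delta$-close to the family, then $u$ has a separating final state with at most $N$ solitons.

\emph{(ii)} If $\delta$ is small enough and $u_0$ is $\delta$-close to the family, then there is $b\in\RR^N$, $|b|\le\delta^{1/2}$, such that the solution with data $u_0+\sum_jb_jY^+(\bar p_j)$ exists for all $t\ge0$ and has a separating final state with exactly $N$ solitons.
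\end{theorem}

\begin{corollary}\label{cor}
\emph{(i)} Among the data whose solutions exist for $t\ge0$ and satisfy $\sup_t\|u(t)\|_{H^1}\le B$, those with a separating final state form a relatively open set in $H^1$.

\emph{(ii)} Let $u$ be bounded in $H^1$ on $[0,\infty)$. Suppose that along one sequence $t_n\to\infty$,
$$
u(t_n)-U(t_n)u_+-\sum_jR(\omega_j,\xi_j,\theta_{j,n},y_{j,n})\to0\quad\text{in }H^1,
$$
where the $\xi_j$ are distinct and $y_{j,n}/t_n\to2\xi_j$. Then $u$ has the final state $(u_+;(\omega_j,\xi_j)_{j=1}^N)$.

\emph{(iii)} If $u$ has a separating final state with $u_+=0$, then there are solitons $R_j(t)$ and $c>0$ with $\|u(t)-\sum_jR_j(t)\|_{H^1}=O(e^{-ct})$.
\end{corollary}

\begin{remark}
These results do not prove the soliton resolution conjecture. They say nothing about excited states, or about solutions that never approach a sum of ground states. In Theorem~\ref{thm:stable}(i), $\delta$ depends on $B$. Some bound is needed there, and solitons can be lost, because arbitrarily small perturbations of a ground state can blow up or scatter \cite{DR}. We also use known spectral properties of the linearization at $Q_1$, whose verification is computer assisted; they are stated in Theorem~\ref{thm:spec}.
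\end{remark}

\subsection{Potentials of three-body type}
Linearizing about $N$ solitons produces a Schr\"odinger operator whose potential fails to decay in $N$ directions at spacetime infinity. Radiation that is merely in $H^1$ keeps pushing the solitons, and we can only expect $\dot p_j-X(p_j)$ to be integrable in time. The potentials may therefore stray from every straight line, and the linear theory has to allow for this.

Theorem~\ref{thm:lin} bounds a solution of the linearized equation by its free part, the forcing, and ten functions of time for each soliton. It assumes only that the potentials are far apart and that each $\dot p_j-X(p_j)$ is small. Like the Fredholm estimates of \cite{GGH}, it holds for both directions of time, although its proof is not microlocal. We write a system of Faddeev type for the parts of the solution near each soliton. The diagonal terms are inverted by freezing the parameters, and the other terms are small by dispersion and local smoothing. Used backwards, the estimate gives Theorem~\ref{thm:final}. Used forwards, it gives Theorems~\ref{thm:char} and~\ref{thm:stable}.

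\subsection{Relation to previous literature}
Without solitons, the final state problem for nonlinear equations was treated in the framework of \cite{GGH} in \cite{GGH2,HJ}. Without radiation, multi-solitons were constructed by Merle \cite{Me}, Martel and Merle \cite{MM}, and, in the supercritical range that contains \eqref{nls}, by C\^ote, Martel and Merle \cite{CMM}. From these works we take the scheme of solving backwards from large times and passing to a limit. From \cite{CMM} we take the use of Brouwer's theorem. C\^ote \cite{Co} prescribed both solitons and a decaying linear wave for generalized KdV equations. To our knowledge Theorem~\ref{thm:final} is the first such result for a non-integrable Schr\"odinger equation with several solitons and arbitrary radiation of finite energy.

For one soliton, the centre-stable manifold of \eqref{nls} was constructed by Schlag \cite{Sch}, and in the critical space by Beceanu \cite{Be12}. Nakanishi and Schlag \cite{NS} classified the radial dynamics slightly above the ground state, and our Lemma~\ref{lem:eject} is modelled on their ejection lemma. Two devices in Section~\ref{sec:three} come from Beceanu's work on one potential \cite{Be11}: damping the discrete modes, and comparing localized propagators in operator norm.

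Linear equations with potentials in uniform motion were studied in \cite{Ya,Gr,RSS1}. Asymptotic stability of Schr\"odinger multi-solitons was proved under spectral hypotheses by Perelman \cite{Pe} and by Rodnianski, Schlag and Soffer \cite{RSS2}, for perturbations with additional spatial decay; see \cite{CM} for one dimension. Chen and Jendrej \cite{CJ} treat Klein--Gordon multi-solitons in the energy space. We know of no earlier version of Theorem~\ref{thm:char} or~\ref{thm:stable} for \eqref{nls} with $N\ge2$.

For general large solutions, Tao \cite{Tao} obtained a concentration-compact attractor in dimensions five and higher. Recently Jia \cite{Jia} and Hassell, Jia and Wu \cite{HJW} have obtained results on scattering outside finitely many thin cones. These works do not describe the solution inside the cones. For wave equations, passages from one sequence of times to all times appear in \cite{JL,CHSh}. Corollary~\ref{cor}(iii) bears on the uniqueness problem for multi-solitons, where a rate of convergence is usually a hypothesis \cite{CF}.

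\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the known results that we use. In Section~\ref{sec:three} we prove the linear estimate, and in Section~\ref{sec:mod} we turn it into an a priori estimate for \eqref{nls}. Theorem~\ref{thm:final} is proved in Section~\ref{sec:final}. The remaining results are proved in Section~\ref{sec:res}.

\section{The free equation and the ground state}\label{sec:prelim}

\subsection{Estimates and local theory}
Put $F(u)=i|u|^2u$, so that \eqref{nls} reads $\partial_tu+i\Delta u=F(u)$. The derivative $F'(R)z=i(2|R|^2z+R^2\bar z)$ is real-linear, and we regard function spaces as real vector spaces.

Let $w(x)=\ang x^{-2}$. Multiplication by $w$ maps $L^6+L^\infty$ to $L^2$, and maps $L^2$ to $L^1\cap L^{6/5}$. The explicit kernel of $U(t)$ gives
\begin{equation}\label{disp}
\|w(\cdot-y)U(t)w(\cdot-y')\|_{L^2\to L^2}\lesssim\ang t^{-3/2}
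\end{equation}
uniformly in $y,y'$. If $\partial_tz+i\Delta z=G$ on an interval containing $t_0$, the endpoint Strichartz estimate \cite{KT} states that
\begin{equation}\label{str}
\|z\|_{L^\infty L^2}+\|z\|_{L^2L^6}\lesssim\|z(t_0)\|_{L^2}+\|G\|_{L^2L^{6/5}}.
\end{equation}
In particular, for $\phi\in H^1$ the norm $\|U(t)\phi\|_{S([T,\infty))}$ is $O(\|\phi\|_{H^1})$. By density it tends to zero as $T\to\infty$. Let $P_{\le\mu}$ and $P_{>\mu}=1-P_{\le\mu}$ be smooth frequency cutoffs. The local smoothing estimate \cite{CS} gives, for $\mu\ge1$,
\begin{equation}\label{smooth}
\|w(\cdot-y)U(t)P_{>\mu}\phi\|_{L^2(\RR;L^2)}\lesssim\mu^{-1/2}\|\phi\|_{L^2}.
\end{equation}

Equation \eqref{nls} is locally well posed in $H^1$, for a time depending only on the norm of the data. It conserves $M(u)=\int|u|^2$ and $E(u)=\int\frac12|\nabla u|^2-\frac14|u|^4$. Every distributional solution in $L^\infty H^1$ is a solution in our sense; see \cite{Caz,Ka}. Hence, by the Arzel\`a--Ascoli theorem in $L^3_{\rm loc}$, a sequence of solutions bounded in $L^\infty H^1$ has a subsequence converging weakly in $H^1$, at each time, to a solution. Finally, $\|F(u)\|_{W^{1,6/5}}\lesssim\|u\|_{H^1}^3$, so solutions lie in $L^2W^{1,6}$ on compact intervals.

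\subsection{The linearized operator}\label{sec:lin}
Let $g_pz(x)=e^{i(\theta+\xi\cdot(x-y))}z(x-y)$, so that $R(p)=g_pQ_\omega$. Galilean invariance says that
\begin{equation}\label{gal}
g_{p(t)}^{-1}U(t-s)g_{p(s)}=e^{-i(t-s)(\Delta+\omega)}\qquad\text{if }\dot p=X(p).
\end{equation}
Put $\SL_\omega=-i(\Delta+\omega)+F'(Q_\omega)$ and $\Omega(z,z')=\operatorname{Im}\int\bar zz'$. Let $\mathcal Z_\omega$ be the span of $iQ_\omega$, $\partial_\omega Q_\omega$, $\partial_{x_l}Q_\omega$ and $ix_lQ_\omega$. Then $g_p\mathcal Z_\omega$ is spanned by the eight derivatives $\partial_aR(p)$ with respect to the components of $p$.

\begin{theorem}[Known]\label{thm:spec}
There are $\lambda>0$ and functions $Y_\omega^\pm(x)=Y_1^\pm(\sqrt\omega x)$, decaying exponentially with all derivatives, such that $\SL_\omega Y^\pm_\omega=\pm\lambda\omega Y_\omega^\pm$, $Y^-_\omega=\overline{Y^+_\omega}$ and $\Omega(Y^+_\omega,Y^-_\omega)\ne0$. The space $\mathcal Z_\omega$ is invariant under $\SL_\omega$ and is $\Omega$-orthogonal to $Y^\pm_\omega$, and $\Omega$ is nondegenerate on it.

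Let $\Pi_\omega$ be the projection onto the span of $\mathcal Z_\omega$ and $Y_\omega^\pm$ along its $\Omega$-orthogonal complement. Then $\Pi_\omega$ commutes with $\SL_\omega$, and
\begin{equation}\label{specest}
\|e^{t\SL_\omega}(1-\Pi_\omega)\|_{L^2\to L^2}\le C,\qquad\|e^{t\SL_\omega}(1-\Pi_\omega)\|_{L^1\to L^\infty}\le C|t|^{-3/2}.
\end{equation}
\end{theorem}

This is proved in \cite{Sch} (see also \cite{We,ES}) from two spectral facts. The first is the gap property, which excludes other discrete eigenvalues and threshold resonances. It was checked numerically in \cite{DS}, and proved in \cite{CHS} for radial functions and in \cite{LY1} in general. The second is the absence of embedded eigenvalues \cite{MS,LY2}. By scaling, $C$ is independent of $\omega$.

Put $Y^\pm(p)=g_pY^\pm_\omega$ and $\SA_p=-i\Delta+F'(R(p))$. Since $i\SA_p$ is symmetric for the real inner product,
\begin{equation}\label{ham}
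\Omega(\SA_pz,z')+\Omega(z,\SA_pz')=0.
\end{equation}
Write $X$ also for differentiation along the vector field $X(p)$. Then $XR=-i\Delta R+F(R)$. Differentiating this identity in $p$, and using \eqref{gal} for $Y^\pm$, we find
\begin{equation}\label{modes}
X\partial_aR=\SA_p\partial_aR-(\partial_aX)\cdot\partial_pR,\qquad XY^\pm=(\SA_p\mp\lambda\omega)Y^\pm.
\end{equation}
Let $d_p(z)\in\RR^{10}$ be the vector with entries $\Omega(z,\partial_aR(p))$ and $\Omega(z,Y^\pm(p))$. For $(\omega,\xi)\in\SK_A$, every norm of $\Pi_\omega g_p^{-1}z$ is $O(|d_p(z)|)$.

We also need the following theorem of Duyckaerts and Roudenko. It is \cite[Theorem 2 and Section 7]{DR}, after applying the symmetries and reversing time.

\begin{theorem}[Known]\label{thm:DR}
Suppose that a solution $W$ converges exponentially in $H^1$ to a soliton as $t\to-\infty$. Then either $W$ is that soliton, or $W$ blows up at a finite time, or $W$ is global and $\|W(t)-U(t)\psi\|_{H^1}\to0$ as $t\to+\infty$ for some $\psi\in H^1$.
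\end{theorem}

\section{Estimates for potentials of three-body type}\label{sec:three}

In this section and the next, constants depend only on $N$ and $A$. We call $C^1$ paths $p_1,\dots,p_N$ on an interval $I$ \emph{$\eta$-admissible}, where $0<\eta\le1$, if
$$
(\omega_j,\xi_j)\in\SK_A,\qquad|\dot p_j-X(p_j)|\le\eta,\qquad|y_j-y_k|\ge\eta^{-1}\quad(j\ne k)
$$
on $I$. We write $R_j=R(p_j(t))$, $g_j=g_{p_j(t)}$ and $V_j=F'(R_j)$.

\begin{theorem}\label{thm:lin}
There is $\eta_0>0$ with the following property. Let the $p_j$ be $\eta_0$-admissible on a compact interval $I$, and let $t_0$ be either endpoint. Suppose that $z\in C(I;L^2)$ and $G\in L^2L^{6/5}$ satisfy
$$
\partial_tz+i\Delta z=\sum_jV_jz+G,
$$
and put $z_0(t)=U(t-t_0)z(t_0)$. Then, with a constant independent of $I$,
\begin{equation}\label{linest}
\|z-z_0\|_{L^\infty L^2\cap L^2L^6}\lesssim\|z_0\|_{L^2(L^6+L^\infty)}+\|G\|_{L^2L^{6/5}}+\sum_j\|d_{p_j}(z)\|_{L^2(I)}.
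\end{equation}
\end{theorem}

Replacing $z(t)$ by $\overline{z(-t)}$ and $p_j(t)$ by $(\omega_j,-\xi_j,-\theta_j,y_j)(-t)$ preserves the hypotheses and the estimate. So we assume that $t_0$ is the left endpoint.

\subsection{An integral system}
Define
$$
\sB_\omega=w^{-1}\big(F'(Q_\omega)-(\SL_\omega+1)\Pi_\omega\big)w^{-1},\qquad
\widetilde\SL_\omega=-i(\Delta+\omega)+w\sB_\omega w.
$$
The operator $\sB_\omega$ is bounded on $L^2$ and is norm continuous in $\omega$. We have $\widetilde\SL_\omega=\SL_\omega(1-\Pi_\omega)-\Pi_\omega$. Thus $e^{\tau\widetilde\SL_\omega}=e^{\tau\SL_\omega}(1-\Pi_\omega)+e^{-\tau}\Pi_\omega$, and \eqref{specest} gives
\begin{equation}\label{damped}
\|we^{\tau\widetilde\SL_\omega}w\|_{L^2\to L^2}\lesssim\ang\tau^{-3/2},\qquad\tau\ge0.
\end{equation}

Put $h_j=wg_j^{-1}z\in L^2(I;L^2)$. Then
\begin{equation}\label{zeq}
\partial_tz+i\Delta z=\sum_kg_kw\sB_{\omega_k}h_k+\widetilde G,\qquad\widetilde G=G+\sum_kg_k(\SL_{\omega_k}+1)\Pi_{\omega_k}g_k^{-1}z.
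\end{equation}
Duhamel's formula yields the system
\begin{equation}\label{faddeev}
h_j=\sum_kK_{jk}h_k+f_j,\qquad f_j(t)=wg_j(t)^{-1}\Big(z_0(t)+\int_{t_0}^tU(t-s)\widetilde G(s)\,ds\Big).
\end{equation}
Here $K_{jk}h(t)=\int_{t_0}^tK_{jk}(t,s)h(s)\,ds$, with
$$
K_{jk}(t,s)=wg_j(t)^{-1}U(t-s)g_k(s)w\sB_{\omega_k(s)}.
$$
By \eqref{disp}, $\|K_{jk}(t,s)\|\lesssim\ang{t-s}^{-3/2}$. In the next two lemmas the paths are $\eta$-admissible and the operators act on $L^2(I;L^2)$. All limits are uniform in $I$ and in the paths.

\subsection{The diagonal terms}
\begin{lemma}\label{lem:diag}
If $\eta$ is small enough, then $\|h\|\lesssim\|(1-K_{jj})h\|$.
\end{lemma}

\begin{proof}
We drop the index $j$. For $\tau>0$ put
$$
k_\omega(\tau)=we^{-i\tau(\Delta+\omega)}w\sB_\omega,\qquad\ell_\omega(\tau)=we^{\tau\widetilde\SL_\omega}w\sB_\omega.
$$
Both have norm $O(\ang\tau^{-3/2})$, and Duhamel's formula gives
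\begin{equation}\label{resolvent}
\ell_\omega(\tau)=k_\omega(\tau)+\int_0^\tau\ell_\omega(\tau-\tau')k_\omega(\tau')\,d\tau'.
\end{equation}

Fix $L\ge1$. We claim that
\begin{equation}\label{freeze}
\|K(t',s)-k_{\omega(t)}(t'-s)\|\le\vartheta\qquad\text{for }s+L^{-1}\le t'\le t\le s+L,
\end{equation}
where $\vartheta=\vartheta(L,\eta)\to0$ as $\eta\to0$. Let $\tilde p$ be the integral curve of $X$ with $\tilde p(s)=p(s)$. Then $|p-\tilde p|=O_L(\eta)$ on $[s,t]$. By \eqref{gal}, with $\tau=t'-s$,
$$
K(t',s)=w\Gamma e^{-i\tau(\Delta+\omega(s))}w\sB_{\omega(s)},\qquad\Gamma=g_{p(t')}^{-1}g_{\tilde p(t')}.
$$
Here $\Gamma z(x)=e^{i(\phi+\beta\cdot x)}z(x+x_0)$, with $\phi,\beta,x_0=O_L(\eta)$. The operator $w\Gamma e^{-i\tau(\Delta+\omega)}w$ has the integral kernel
$$
(4\pi i\tau)^{-3/2}w(x)w(x')\exp i\big(\phi+\beta\cdot x-\tau\omega+|x+x_0-x'|^2/4\tau\big).
$$
By dominated convergence this is a continuous function of $(\tau,\omega,\phi,\beta,x_0)$, for $\tau>0$, with values in $L^2(\RR^6)$. It is uniformly continuous on compact sets. Since also $|\omega(t)-\omega(s)|\le L\eta$, the claim follows.

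Let $\Lambda h(t)=\int_{t_0}^t\ell_{\omega(t)}(t-s)h(s)\,ds$. This is a bounded operator, by Young's inequality. By \eqref{resolvent}, the kernel of $(1+\Lambda)(1-K)-1$ is
$$
k_{\omega(t)}(t-s)-K(t,s)+\int_s^t\ell_{\omega(t)}(t-t')\big(k_{\omega(t)}(t'-s)-K(t',s)\big)\,dt'.
$$
Its norm is always $O(\ang{t-s}^{-3/2})$. For $L^{-1}\le t-s\le L$ it is $O(\vartheta+L^{-1}\ang{t-s}^{-3/2})$, by \eqref{freeze}. Hence
$$
\|(1+\Lambda)(1-K)-1\|\lesssim L^{-1/2}+L\vartheta.
$$
Choose $L$ large and then $\eta$ small, so that the left side is at most $1/2$. Then $\|h\|\le2\|1+\Lambda\|\,\|(1-K)h\|$.
\end{proof}

\subsection{The off-diagonal terms}
\begin{lemma}\label{lem:off}
If $j\ne k$, then $\|K_{jk}\|\to0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Put $w_j(t)=w(\cdot-y_j(t))$. The $g_j$ are unitary and $g_jw=w_jg_j$. So it suffices to consider the operator with kernel $w_j(t)U(t-s)w_k(s)$, $s<t$. By \eqref{disp}, the part with $t-s\ge L$ has norm $O(L^{-1/2})$. In the remaining part we insert $1=P_{\le\mu}+P_{>\mu}$.

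The $y_j$ have bounded speed, so $w_j(t)\le C_Lw_j(s)$ for $0\le t-s\le L$. By \eqref{smooth},
$$
\|w_j(t)U(t-s)P_{>\mu}\phi\|_{L^2_t([s,s+L]\cap I;L^2)}\le C_L\mu^{-1/2}\|\phi\|_{L^2}.
$$
Split the $s$-integral into intervals of length $L$ and use Minkowski's inequality on each. The outputs have bounded overlap in $t$, so the high-frequency part has norm at most $C_L\mu^{-1/2}$.

For $|\tau|\le L$ the convolution kernels of $U(\tau)P_{\le\mu}$ form a bounded set of Schwartz functions. Peetre's inequality then gives
$$
\|w_j(t)U(t-s)P_{\le\mu}w_k(s)\|\le C_{L,\mu}\ang{y_j(t)-y_k(s)}^{-2}\le C'_{L,\mu}\eta^2.
$$
Choose $L$ large, then $\mu$ large, and finally $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
By \eqref{str}, the right side of \eqref{linest} controls $\|\widetilde G\|_{L^2L^{6/5}}$ and each $\|f_j\|_{L^2L^2}$. Lemmas~\ref{lem:diag} and~\ref{lem:off}, applied to \eqref{faddeev}, give $\sum_j\|h_j\|\lesssim\sum_j\|f_j\|$. Now apply \eqref{str} to $z-z_0$, using \eqref{zeq}.
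\end{proof}

\section{Modulation and the a priori estimate}\label{sec:mod}

\subsection{Decompositions}
\begin{defn}\label{def:dec}
A \emph{decomposition} of a solution $u$ on $I$, with constants $(A,\eta)$, is an expression $u=\sum_jR(p_j(t))+\ep$, with $C^1$ paths $p_j$, such that on $I$
\begin{gather}
\Omega(\ep,\partial_aR_j)=0\quad\text{for all }a,j,\label{orth}\\
(\omega_j,\xi_j)\in\SK_A,\qquad\|\ep\|_{L^3}\le\eta,\qquad|y_j-y_k|\ge\eta^{-1}\quad(j\ne k).\notag
\end{gather}
\end{defn}

Choose $\gamma=\gamma(A)>0$ so that $R(p)$, $Y^\pm(p)$ and their derivatives of order at most three in $(p,x)$ are $O(e^{-2\gamma|x-y|})$ for $(\omega,\xi)\in\SK_A$. Put
$$
q=\sum_{j\ne k}e^{-\gamma|y_j-y_k|},\qquad\chi=\sum_je^{-\gamma|x-y_j|}.
$$
A product of two of these functions, attached to different solitons, is $O(q\chi)$. Note that $q\lesssim\eta$ for a decomposition.

\begin{lemma}\label{lem:ift}
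Suppose that $\|u-\sum_jR(\tilde p_j)\|_{L^3}\le\eta'$, where $(\tilde\omega_j,\tilde\xi_j)\in\SK_A$. If $\eta'$ is small enough and the $\tilde y_j$ are far enough apart, then there are $p_j=\tilde p_j+O(\eta')$ for which $\ep=u-\sum_jR(p_j)$ satisfies \eqref{orth}. They are unique in a neighbourhood of $(\tilde p_j)$ of fixed size, and they depend smoothly on $u$.
\end{lemma}

\begin{proof}
At $p=\tilde p$ the left sides of \eqref{orth} are $O(\eta')$. Their Jacobian in $p$ is within $O(\eta'+q)$ of the block diagonal matrix with blocks $-\Omega(\partial_bR_j,\partial_aR_j)$. These blocks have uniformly bounded inverses, by Theorem~\ref{thm:spec}. The second derivatives are uniformly bounded, so the implicit function theorem applies.
\end{proof}

The equations involve $u$ only through pairings with Schwartz functions, and solutions are $C^1$ with values in $H^{-1}$. So along a solution the $p_j$ are $C^1$. If the inequalities in Definition~\ref{def:dec} are strict on a compact interval, the decomposition extends to a larger one, and it depends continuously on the data.

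Given a decomposition, put $m_j=\dot p_j-X(p_j)$ and $a_j^\pm=\Omega(\ep,Y^\mp(p_j))$. We write $m$ and $a^\pm$ for the corresponding vectors. The remainder satisfies
\begin{equation}\label{epeq}
\partial_t\ep+i\Delta\ep=\sum_jV_j\ep+G,\qquad G=\SN-\sum_jm_j\cdot\partial_pR_j,
\end{equation}
where $\SN=F(u)-\sum_jF(R_j)-\sum_jV_j\ep$.

\begin{lemma}\label{lem:mod}
Let $\eta$ be small, and put $\nu=\|\ep\|_{L^6+L^\infty}$. Then
\begin{gather}
|m|+|\dot a_j^\pm\mp\lambda\omega_ja_j^\pm|\lesssim q+\min(\|\ep\|_{L^3},\nu)^2,\label{modeq}\\
\|G\|_{L^{6/5}}\lesssim q+\|\ep\|_{L^3}\nu+\|\ep\|_{L^{18/5}}^3,\qquad\|G\|_{W^{1,6/5}}\lesssim q+\eta\|\ep\|_{W^{1,6}},\label{Gest}\\
\|a^\pm\|_{L^2(I)}\lesssim\sup_I|a^\pm|+\big\|q+\|\ep\|_{L^3}\nu\big\|_{L^2(I)}.\label{aL2}
\end{gather}
\end{lemma}

\begin{proof}
Expanding the cubic polynomial $F$, we have
$$
|\SN|\lesssim\chi(q+|\ep|^2)+|\ep|^3,\qquad|\nabla\SN|\lesssim\chi(q+|\ep|^2)+\big(\chi q+\chi|\ep|+|\ep|^2\big)|\nabla\ep|.
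$$
Differentiate \eqref{orth} in time, and write $\partial_t\ep=\SA_{p_j}\ep+\sum_{k\ne j}V_k\ep+G$. By \eqref{ham}, \eqref{modes} and \eqref{orth},
$$
\Omega(\SA_{p_j}\ep,\partial_aR_j)+\Omega(\ep,X\partial_aR_j)=0.
$$
What remains is
$$
\Omega(m_j\cdot\partial_pR_j,\partial_aR_j)=O\Big(\eta|m|+q+\int\chi(|\ep|^2+|\ep|^3)\Big).
$$
As $\|\ep\|_{L^3}\le1$, H\"older's inequality bounds the integral both by $C\|\ep\|_{L^3}^2$ and by $C\nu^2$. Inverting the matrix on the left gives the bound for $m$. The same computation, with $Y^\mp(p_j)$ in place of $\partial_aR_j$, gives the bound for $\dot a_j^\pm$.

The estimates \eqref{Gest} follow from \eqref{modeq} and H\"older's inequality with $\frac56=\frac13+\frac13+\frac16$. For \eqref{aL2}, integrate the equation for $a^+$ from the right endpoint and that for $a^-$ from the left endpoint, and use Young's inequality.
\end{proof}

\subsection{The a priori estimate}
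\begin{proposition}\label{prop:ap}
There is $\eta=\eta(N,A)>0$ such that the following holds. Let $u$ have a decomposition with constants $(A,\eta)$ on a compact interval $I$. Let $t_0$ be an endpoint, and put $a^*=a^+$ if it is the left one and $a^*=a^-$ otherwise. Let $v=U(t)\phi$ with $\phi\in H^1$, and set
$$
\mathcal D=\|(\ep-v)(t_0)\|_{H^1}+\|v\|_{S(I)}+\sup_I|a^*|+\|q\|_{L^2(I)}+\sup_Iq.
$$
Then
\begin{gather}
\|\ep\|_{S(I)}+\|\ep-v\|_{L^\infty H^1}+\|\partial_t\ep+i\Delta\ep\|_{L^2W^{1,6/5}}\lesssim\mathcal D,\label{ap}\\
\int_I|m|\,dt\lesssim\mathcal D^2+\|q\|_{L^1(I)}.\label{apm}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{modeq} the paths are $\eta_0$-admissible if $\eta$ is small. All the norms in \eqref{ap} are finite. The component of $(a^+,a^-)$ other than $a^*$ is damped as we move away from $t_0$, and at $t_0$ it is $O(\|\ep(t_0)\|_{L^3})=O(\mathcal D)$. So \eqref{modeq} gives
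$$
\sup_I\big(|a^+|+|a^-|\big)\lesssim\mathcal D+\eta\|\ep\|_{S(I)}.
$$
By \eqref{orth}, the only nonzero entries of $d_{p_j}(\ep)$ are $a_j^\pm$. Also $U(t-t_0)\ep(t_0)$ differs from $v$ by $O(\mathcal D)$ in $L^\infty H^1\cap L^2W^{1,6}$. Apply Theorem~\ref{thm:lin} to \eqref{epeq}, using \eqref{Gest} and \eqref{aL2}. We obtain
$$
\|\ep\|_{L^2L^6}+\|\ep-v\|_{L^\infty L^2}\lesssim\mathcal D+\eta\|\ep\|_{S(I)}.
$$

Next apply Theorem~\ref{thm:lin} to $\partial_{x_l}\ep$. Its forcing term is $\partial_{x_l}G+\sum_j(\partial_{x_l}V_j)\ep$. Both $\|(\partial_{x_l}V_j)\ep\|_{L^{6/5}}$ and $|d_{p_j}(\partial_{x_l}\ep)|$ are $O(\|\ep\|_{L^6})$. So the same bound holds with one derivative. Since $\|\ep\|_{L^3}\le\|v\|_{L^3}+C\|\ep-v\|_{H^1}$, we get
$$
\|\ep\|_{S(I)}+\|\ep-v\|_{L^\infty H^1}\lesssim\mathcal D+\eta\|\ep\|_{S(I)},
$$
and the last term can be absorbed. The remaining bounds follow from \eqref{Gest} and \eqref{modeq}.
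\end{proof}

From now on $\eta$ denotes the constant of Proposition~\ref{prop:ap}. For a family $(\bar\omega_j,\bar\xi_j)$ with distinct $\bar\xi_j$, we choose $A$ so that the family lies in the interior of $\SK_A$. We put $\sigma=\min_{j\ne k}|\bar\xi_j-\bar\xi_k|$, with $\sigma=1$ if $N\le1$. Constants may now depend on the family.

\section{The final state problem}\label{sec:final}

\subsection{Solutions on finite intervals}
Fix a separating final state $(u_+;(\bar\omega_j,\bar\xi_j))$ and put $v=U(t)u_+$. Define
$$
\rho(t)=\|v\|_{S([t,\infty))}+(1+t)^{-1/2},\qquad\kappa(t)=\frac1t\int_0^t\rho(s)\,ds.
$$
The function $\rho$ is continuous and decreases to zero. Hence $\kappa$ is $C^1$ and decreases to zero, with $\kappa\ge\rho$ and $|\dot\kappa|\le\kappa/t$. Below, constants are independent of $T_0$ and $T$.

\begin{proposition}\label{prop:finite}
If $T_0$ is large enough, then for every $T>T_0$ there is a solution on $[T_0,T]$ with a decomposition satisfying $|y_j-2\bar\xi_jt|\le\sigma t/2$ and
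\begin{equation}\label{unif}
\|\ep(t)-v(t)\|_{H^1}\lesssim\kappa(t),\qquad|m|+|\omega_j-\bar\omega_j|+|\xi_j-\bar\xi_j|\lesssim\kappa(t)^2.
\end{equation}
\end{proposition}

\begin{proof}
Given a decomposition, put
$$
b(t)=\kappa(t)^{-3/2}a^-(t)\in\RR^N,\qquad c_j(t)=\frac{2(y_j(t)-2\bar\xi_jt)}{\sigma t}\in\RR^3.
$$
Let $\mathbb B\subset\RR^N\times\RR^{3N}$ be the product of the closed unit balls. If $(b,c)\in\mathbb B$, then $|y_j-y_k|\ge\sigma t$. The contributions of $q$ on $[t,T]$ are then exponentially small, and in particular $O(\kappa(t)^2)$.

\emph{Step 1: the data.} Given $(b^0,c^0)\in\mathbb B$, choose $p_j(T)$ with
$$
(\omega_j,\xi_j,\theta_j)(T)=(\bar\omega_j,\bar\xi_j,0),\qquad c(T)=c^0.
$$
Put $\ep(T)=v(T)+\zeta_T$, with $\zeta_T$ in the span of the $10N$ functions $\partial_aR_j$ and $Y^\pm(p_j)$. We choose $\zeta_T$ so that \eqref{orth} holds, $a^+(T)=0$ and $b(T)=b^0$. By Theorem~\ref{thm:spec} and the separation, this linear system has a uniformly bounded inverse. So $\zeta_T$ depends continuously on $(b^0,c^0)$, and
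\begin{equation}\label{zetaT}
\|\zeta_T\|_{H^1}\lesssim\kappa(T)^{3/2}+\|v(T)\|_{L^3+L^\infty}\lesssim\kappa(T).
\end{equation}
Solve \eqref{nls} backwards from $u(T)=\sum_jR(p_j(T))+\ep(T)$.

\emph{Step 2: the bootstrap.} Suppose that on $[t,T]$, with $t\ge T_0$, the solution exists, has a decomposition, and satisfies $(b,c)\in\mathbb B$. Proposition~\ref{prop:ap} with $t_0=T$ applies, with $\mathcal D\lesssim\kappa(t)$. Together with \eqref{modeq} it gives \eqref{unif} and $\|\ep(t)\|_{L^3}\lesssim\kappa(t)$.

For $T_0$ large, the inequalities in Definition~\ref{def:dec} therefore hold with room to spare, and $u$ is bounded in $H^1$. So the solution and the decomposition continue backwards for as long as $t\ge T_0$ and $(b,c)\in\mathbb B$, and slightly beyond.

\emph{Step 3: the choice of $(b^0,c^0)$.} While $(b,c)\in\mathbb B$, \eqref{modeq} and \eqref{unif} give
$$
\dot b_j=-\lambda\omega_jb_j+O(\kappa^{1/2}+t^{-1}),\qquad t\,\dot c_j=-c_j+O(\kappa^2).
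$$
For $T_0$ large, it follows that $\frac d{dt}|b|^2<0$ when $|b|=1$, and $\frac d{dt}|c|^2<0$ when $|c|=1$. Going backwards, the path $(b,c)$ thus leaves $\mathbb B$ transversally as soon as it meets $\partial\mathbb B$.

Suppose that it meets $\partial\mathbb B$ at some time in $[T_0,T]$ for every $(b^0,c^0)$. Then the exit time and the exit point depend continuously on $(b^0,c^0)$. The exit point defines a retraction of $\mathbb B$ onto $\partial\mathbb B$, contrary to Brouwer's theorem. So for some choice the path stays in $\mathbb B$ on $[T_0,T]$, and Step 2 gives the result.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem~\ref{thm:final}(i)]
Let $u_n$ be given by Proposition~\ref{prop:finite} with $T=T_n\to\infty$. Adjust each phase by a multiple of $2\pi$, so that it is bounded at time $T_0$. The $u_n$ are bounded in $H^1$, and their parameters are bounded in $C^1$ on compact intervals.

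Along a subsequence the parameters converge locally uniformly to paths $p_j$, and $u_n(t)\rightharpoonup u(t)$, where $u$ is a solution on $[T_0,\infty)$. Condition \eqref{orth} passes to the limit, so the $p_j$ are $C^1$ by Lemma~\ref{lem:ift}. The bounds of Proposition~\ref{prop:finite} pass to the limit too, by weak lower semicontinuity. Finally, $R(p)$ is Lipschitz in $(\omega,\xi)\in\SK_A$ with values in $H^1$, uniformly in $(\theta,y)$. Hence $u$ has the required final state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:final}(ii)]
Let the prescribed solitons be $R(\bar p_j(t))$. The dispersive estimate gives
$$
\|v\|_{L^\infty}\lesssim t^{-3/2},\quad\|v\|_{W^{1,6}}\lesssim t^{-1},\quad\|v\|_{L^3}\lesssim t^{-1/2},\quad\|v\|_{L^{18/5}}^3\lesssim t^{-2},
$$
so $\kappa$ is comparable to $t^{-1/2}$. Repeat the proof of Proposition~\ref{prop:finite}, but take $p_j(T)=\bar p_j(T)$ and vary only $b^0$. We show that, in the situation of Step 2,
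\begin{equation}\label{exact}
|p_j(t)-\bar p_j(t)|\lesssim t^{-1/2}.
\end{equation}

Put $\zeta=\ep-v$, and take all norms on $[t,T]$. By \eqref{zetaT}, $\|\zeta_T\|_{H^1}\lesssim T^{-3/4}$. We have $|a^-|\lesssim t^{-3/4}$ by assumption, and $|a^+|\lesssim t^{-1}$ by \eqref{modeq} and $a^+(T)=0$. Moreover, at time $s$,
$$
\nu\le Cs^{-3/2}+\|\zeta\|_{L^6},\qquad\|\ep\|_{L^{18/5}}^3\lesssim s^{-2}+\kappa^2\|\zeta\|_{L^6}.
$$
Theorem~\ref{thm:lin}, with \eqref{aL2} and the first bound in \eqref{Gest}, now gives
$$
\|\zeta\|_{L^2L^6}\lesssim t^{-3/4}+\kappa(t)\|\zeta\|_{L^2L^6}.
$$
For $T_0$ large we conclude that $\|\nu\|_{L^2}\lesssim t^{-3/4}$, and so $\int_t^T|m|\lesssim t^{-3/2}$. Thus $\omega_j-\bar\omega_j$ and $\xi_j-\bar\xi_j$ are $O(t^{-3/2})$. Integrating once more proves \eqref{exact}.

By \eqref{exact}, $|c|<1$ throughout. So Step 3 applies with the unit ball of $\RR^N$ in place of $\mathbb B$. We pass to the limit as before, and \eqref{unif} and \eqref{exact} give the result.
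\end{proof}

\section{Resolution into solitons and radiation}\label{sec:res}

\subsection{Solutions that stay near a multi-soliton}
\begin{proposition}\label{prop:scatter}
Suppose that $u$ has a decomposition on $[T,\infty)$ with $q\in L^1$. Then $u$ has a final state with $N$ solitons, whose parameters are the limits of $(\omega_j(t),\xi_j(t))$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:ap} on $[T,T']$, with $t_0=T$ and $v=0$. Since $|a^+|\lesssim\eta$ and $q\in L^1\cap L^\infty$, the quantity $\mathcal D$ is bounded independently of $T'$. Thus $\partial_t\ep+i\Delta\ep\in L^2([T,\infty);W^{1,6/5})$. By \eqref{str}, $U(-t)\ep(t)$ converges in $H^1$ to some $u_+$. In particular $\|\ep\|_{L^3}\to0$.

By \eqref{apm}, $m\in L^1$, so $\omega_j$ and $\xi_j$ converge. The function $q$ is Lipschitz and integrable, so it tends to zero. Hence $|y_j-y_k|\to\infty$, and $m\to0$ by \eqref{modeq}.
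\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
If the $L^3$ distance in the hypothesis is small enough, Lemma~\ref{lem:ift} gives a decomposition for large $t$, with $2A$ in place of $A$. Taking $D=2/\gamma(2A)$ makes $q=O(t^{-2})$. Now apply Proposition~\ref{prop:scatter}.
\end{proof}

\subsection{Ejection}
Fix a family $(\bar\omega_j,\bar\xi_j)$ with distinct $\bar\xi_j$.

\begin{lemma}\label{lem:eject}
There are $\kappa_0,c_0>0$ such that the following holds for all small $\delta$. Let $u(0)$ be $\delta$-close to the family, as in \eqref{close}, and put $v=U(t)\ep_0$. Then $u$ exists and has a decomposition up to the first time $t^*\in(0,\infty]$ at which $|a^+|=\kappa_0$. Put $\alpha(t)=\delta+\sup_{[0,t]}|a^+|$. For finite $t\le t^*$,
\begin{gather}
\|\ep\|_{S([0,t])}+\|\ep-v\|_{L^\infty([0,t];H^1)}+\|\partial_t\ep+i\Delta\ep\|_{L^2([0,t];W^{1,6/5})}\lesssim\alpha(t),\label{e1}\\
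|m|+|\dot a_j^+-\lambda\omega_ja_j^+|\lesssim\alpha^2,\qquad|\omega_j-\bar\omega_j|+|\xi_j-\bar\xi_j|\lesssim\delta+\alpha^2,\label{e2}\\
|y_j-y_k|\ge(2\delta)^{-1}+\sigma t,\qquad(y_j-y_k)\cdot(\bar\xi_j-\bar\xi_k)\ge\sigma^2t-C\delta\qquad(j\neq k).\label{e3}
\end{gather}
If $t^*=\infty$, then $u$ has a separating final state with $N$ solitons. If $t^*<\infty$, then
\begin{equation}\label{e4}
t^*\ge c_0\log(1/\delta)-C,\qquad\alpha(t)\lesssim\delta+e^{-c_0(t^*-t)}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ift} there is a decomposition at time zero, with $|p_j(0)-\bar p_j|+\|\ep(0)-\ep_0\|_{H^1}\lesssim\delta$. Suppose that it exists on $[0,t]$, with $|a^+|\le\kappa_0$ and $|\dot y_j-2\bar\xi_j|\le\sigma/10$.

The sign condition in \eqref{close} gives
$$
|\bar y_j-\bar y_k+2t(\bar\xi_j-\bar\xi_k)|\ge(\delta^{-1}+2\sigma t)/\sqrt2,
$$
and \eqref{e3} follows. Hence $\|q\|_{L^1\cap L^\infty}\lesssim\delta^2$. Proposition~\ref{prop:ap} with $t_0=0$ has $\mathcal D\lesssim\alpha(t)$. Together with \eqref{modeq} it gives \eqref{e1} and \eqref{e2}.

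For $\kappa_0$ and $\delta$ small, these bounds improve all our assumptions except $|a^+|\le\kappa_0$, and they keep $u$ bounded in $H^1$. So the solution and the decomposition continue up to $t^*$. If $t^*=\infty$, Proposition~\ref{prop:scatter} applies, and the limiting velocities are distinct by \eqref{e2}.

Suppose that $t^*<\infty$. Choose $C_1\ge1$ with $|a^+(0)|<C_1\delta$, and let $t_1$ be the first time at which $|a^+|=C_1\delta$. At any time when $|a^+(t)|=\sup_{[0,t]}|a^+|\ge\delta$, we have $\alpha\le2|a^+|$. For $\kappa_0$ small, \eqref{e2} then gives $c|a^+|\le\frac d{dt}|a^+|\le C|a^+|$. Therefore $|a^+|$ is increasing on $[t_1,t^*]$ and satisfies these inequalities there. This proves \eqref{e4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}(ii)]
For $|b|\le\delta^{1/2}$ the modified data are $C\delta^{1/2}$-close to the family. Since $\Omega(\partial_aR,Y^-)=0$, the shift of parameters in Lemma~\ref{lem:ift} affects $a^+$ only at second order. Hence
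$$
a_j^+(0)=\Omega(Y^+_{\bar\omega_j},Y^-_{\bar\omega_j})\,b_j+O(\delta).
$$
Let $\tau(b)\ge0$ be the first time at which $|a^+|\ge\delta^{2/3}$. On $[0,\tau(b)]$ we have $\alpha\lesssim\delta^{1/2}$. So \eqref{e2} gives $\frac d{dt}|a^+|>0$ when $|a^+|=\delta^{2/3}$.

Suppose that $\tau(b)$ is finite for every $b$. Then $\tau$ is continuous, and $b\mapsto a^+(\tau(b))$ is a continuous map on the ball with no zero. On the boundary sphere $\tau=0$, and this map is within $O(\delta)$ of an invertible linear map, so it has nonzero degree. This is a contradiction. Hence $\tau(b)=\infty$ for some $b$, and then $t^*=\infty$.
\end{proof}

\subsection{Bounded solutions}
\begin{proof}[Proof of Theorem~\ref{thm:stable}(i)]
We use induction on $N$, with $B$ fixed. For $N=0$ there is no $a^+$, so $t^*=\infty$ and Lemma~\ref{lem:eject} gives the result. Let $N\ge1$, and assume the result for all proper subfamilies.

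Suppose that it fails for the given family. Then there are solutions $u_n$, bounded by $B$ and with $\delta_n$-close data, $\delta_n\to0$, for which the conclusion fails. By Lemma~\ref{lem:eject} their exit times $t_n$ are finite, and $t_n\to\infty$. The corresponding free waves $v_n$ are bounded in $H^1$ and tend to zero in $S([0,\infty))$. Let $x_{j,n}$ be the position of the $j$th soliton of $u_n$ at time $t_n$. By \eqref{e3}, $|x_{j,n}-x_{k,n}|\to\infty$ for $j\neq k$.

\emph{Step 1: the limiting profiles.} Along a subsequence,
$$
u_n(t_n+t,\cdot+x_{j,n})\rightharpoonup W_j(t)\quad\text{in }H^1\text{ for all }t\in\RR,
$$
where $W_j$ is a global solution. We may assume that for $t\le0$ the translated parameters of the $j$th soliton converge locally uniformly, modulo $2\pi$ in the phase, to a path $p_j(t)$. The translates of $v_n$ and of the other solitons tend weakly to zero. So \eqref{e1}, \eqref{e2} and \eqref{e4} give, for $t\le0$,
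$$
\|W_j(t)-R(p_j(t))\|_{H^1}+|\dot p_j-X(p_j)|+|\omega_j-\bar\omega_j|+|\xi_j-\bar\xi_j|\lesssim e^{c_0t}.
$$
Thus, as $t\to-\infty$, $W_j$ converges exponentially to a soliton with parameters $(\bar\omega_j,\bar\xi_j)$. In particular it has the mass and energy of that soliton. By Theorem~\ref{thm:DR}, either $W_j$ is that soliton, or it scatters as $t\to+\infty$. Let $J$ be the set of indices of the first kind.

The function $W_j(0)-R(p_j(0))$ is $O(\kappa_0)$ in $H^1$ and satisfies \eqref{orth} for the $j$th soliton. If $j\in J$, the uniqueness in Lemma~\ref{lem:ift} shows that it vanishes, and so $a_j^+(t_n)\to0$. Since $|a^+(t_n)|=\kappa_0$, the set $J$ is a proper subset of $\{1,\dots,N\}$.

\emph{Step 2: nothing else is left over.} Fix $L>0$. Put $z_n=u_n-v_n$ and
$$
r_n=z_n(t_n+L)-\sum_jW_j(L,\cdot-x_{j,n}).
$$
We claim that $r_n\to0$ in $H^1$.

We first show that $\ang{z_n,v_n}$ and $\ang{\nabla z_n,\nabla v_n}$ tend to zero at time $t_n+L$. At time $t_n$ we have $z_n=\sum_jR_j+(\ep_n-v_n)$. The pairings of $v_n$ with the $R_j$ tend to zero, because $v_n\to0$ in $L^3$. The function $\ep_n-v_n$ is $O(\delta_n)$ in $H^1$ at time zero, and by \eqref{e1} its forcing term is bounded in $L^2([0,t_n];W^{1,6/5})$. As $v_n$ is a free wave tending to zero in $L^2W^{1,6}$, these pairings tend to zero too. On $[t_n,t_n+L]$ the forcing term of $z_n$ is $F(u_n)$, which is bounded in $L^2W^{1,6/5}$. So the pairings change by $o(1)$ on that interval.

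Also $r_n(\cdot+x_{j,n})\rightharpoonup0$ for each $j$. Evaluating the mass at times $0$ and $t_n+L$, we find
$$
\sum_jM(W_j)+M(v_n)+o(1)=M(u_n)=\sum_jM(W_j)+M(v_n)+M(r_n)+o(1).
$$
Hence $r_n\to0$ in $L^2$. By interpolation, $r_n$ and $v_n$ tend to zero in $L^4$. The same comparison for the energy now gives
$$
\sum_jE(W_j)+\tfrac12\|\nabla v_n\|_{L^2}^2=\sum_jE(W_j)+\tfrac12\|\nabla v_n\|_{L^2}^2+\tfrac12\|\nabla r_n\|_{L^2}^2+o(1).
$$
This proves the claim.

\emph{Step 3: induction.} We can write
\begin{gather*}
u_n(t_n+L)=\sum_{j\in J}W_j(L,\cdot-x_{j,n})+\ep_n',\\
\ep_n'=r_n+v_n(t_n+L)+\sum_{j\notin J}W_j(L,\cdot-x_{j,n}).
\end{gather*}
The terms with $j\in J$ are solitons with parameters $(\bar\omega_j,\bar\xi_j)$, centred within $C_L$ of $x_{j,n}$. For $j\notin J$, scattering implies that $\|U(t)W_j(L)\|_{S([0,\infty))}\to0$ as $L\to\infty$.

Let $\delta'$ be the constant given by the inductive hypothesis for the subfamily $J$. Choose $L$ large and then $n$ large. Then $\|U(t)\ep_n'\|_{S([0,\infty))}\le\delta'$. The geometric conditions in \eqref{close} hold by \eqref{e3}, because $t_n\to\infty$. So $u_n(t_n+L)$ is $\delta'$-close to the subfamily, and $u_n$ has a separating final state with at most $|J|$ solitons. This contradicts the choice of $u_n$.
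\end{proof}

\subsection{Consequences}
\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Let $u$ have a separating final state, and let $\delta$ be given by Theorem~\ref{thm:stable}(i) for its family of solitons. Since $y_j(t)/t\to2\xi_j$, the function $u(T)$ is $\delta/2$-close to that family for large $T$. By continuity of the flow, nearby solutions are $\delta$-close at time $T$, and the theorem applies to them.

(ii) For large $n$, Theorem~\ref{thm:stable}(i) applies at time $t_n$. So $u$ has some separating final state. For bounded $(\omega,\xi)$ with $\omega$ bounded below, the dispersive estimate shows that $U(-t_n)R(p)\rightharpoonup0$, uniformly in $(\theta,y)$. Hence the radiation in that final state is the weak limit of $U(-t_n)u(t_n)$, which is $u_+$. The two sums of separated solitons then differ by $o(1)$ in $H^1$ at the times $t_n$. So they have the same parameters $(\omega_j,\xi_j)$, up to order.

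(iii) By Lemma~\ref{lem:ift} there is a decomposition for large $t$, with $\|\ep\|_{H^1}\to0$ and $q=O(e^{-ct})$. Put $\beta(t)=\sup_{s\ge t}\|\ep(s)\|_{H^1}$. Apply Proposition~\ref{prop:ap} on $[t,T]$ with $t_0=T$ and $v=0$, and let $T\to\infty$. This gives
$$
\beta(t)\lesssim\sup_{s\ge t}|a^-(s)|+e^{-ct}.
$$
By \eqref{modeq}, for $s\ge t+L$,
$$
|a^-(s)|\lesssim e^{-\lambda L/A}\beta(t)+\beta(t)^2+e^{-ct}.
$$
Fix $L$ large. Then $\beta(t+L)\le\frac12\beta(t)+Ce^{-ct}$ for large $t$, so $\beta$ decays exponentially. By \eqref{modeq} so does $m$. Therefore each $p_j$ converges exponentially to an integral curve of $X$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be11} M. Beceanu, New estimates for a time-dependent Schr\"odinger equation, \emph{Duke Math. J.} 159 (2011).
\bibitem{Be12} M. Beceanu, A critical center-stable manifold for Schr\"odinger's equation in three dimensions, \emph{Comm. Pure Appl. Math.} 65 (2012).
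\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, 2003.
\bibitem{CJ} G. Chen and J. Jendrej, Asymptotic stability and classification of multi-solitons for Klein--Gordon equations, \emph{Comm. Math. Phys.} 405 (2024).
\bibitem{CM} G. Chen and A. Moutinho, Asymptotic stability of multi-solitons for 1D supercritical NLS, preprint.
\bibitem{CHSh} X. Chen, J. Holmer and S. Shen, A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation, arXiv:2611.17291.
\bibitem{CS} P. Constantin and J.-C. Saut, Local smoothing properties of dispersive equations, \emph{J. Amer. Math. Soc.} 1 (1988).
\bibitem{CHS} O. Costin, M. Huang and W. Schlag, On the spectral properties of $L_\pm$ in three dimensions, \emph{Nonlinearity} 25 (2012).
\bibitem{Co} R. C\^ote, Construction of solutions to the subcritical gKdV equations with a given asymptotical behavior, \emph{J. Funct. Anal.} 241 (2006).
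\bibitem{CF} R. C\^ote and X. Friederich, On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 46 (2021).
\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations, \emph{Rev. Mat. Iberoam.} 27 (2011).
\bibitem{DS} L. Demanet and W. Schlag, Numerical verification of a gap condition for a linearized nonlinear Schr\"odinger equation, \emph{Nonlinearity} 19 (2006).
\bibitem{DR} T. Duyckaerts and S. Roudenko, Threshold solutions for the focusing 3D cubic Schr\"odinger equation, \emph{Rev. Mat. Iberoam.} 26 (2010).
\bibitem{ES} M. B. Erdo\u{g}an and W. Schlag, Dispersive estimates for Schr\"odinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: II, \emph{J. Anal. Math.} 99 (2006).
\bibitem{GGH} J. Gell-Redman, S. Gomes and A. Hassell, Propagation estimates and Fredholm analysis for the time-dependent Schr\"odinger equation, arXiv preprint, 2022.
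\bibitem{GGH2} J. Gell-Redman, S. Gomes and A. Hassell, Scattering regularity for small data solutions of the nonlinear Schr\"odinger equation, preprint.
\bibitem{Gr} G. M. Graf, Phase space analysis of the charge transfer model, \emph{Helv. Phys. Acta} 63 (1990).
\bibitem{HJ} A. Hassell and Q. Jia, The final state problem for the nonlinear Schr\"odinger equation in dimensions 1, 2 and 3, preprint.
\bibitem{HJW} A. Hassell, Q. Jia and X. Wu, Scattering in spacetime cones for the nonlinear Schr\"odinger equation, arXiv:2610.29265.
\bibitem{JL} J. Jendrej and A. Lawrie, Soliton resolution for the energy-critical nonlinear wave equation in the radial case, \emph{Ann. PDE} 9 (2023).
\bibitem{Jia} Q. Jia, Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data, arXiv:2608.20072.
\bibitem{Ka} T. Kato, On nonlinear Schr\"odinger equations, II. $H^s$-solutions and unconditional well-posedness, \emph{J. Anal. Math.} 67 (1995).
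\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).
\bibitem{LY1} D. Li and K. Yang, On the gap property of a linearized NLS operator, preprint.
\bibitem{LY2} D. Li and K. Yang, The linearized cubic NLS has no embedded eigenvalue, preprint.
\bibitem{MM} Y. Martel and F. Merle, Multi solitary waves for nonlinear Schr\"odinger equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006).
\bibitem{MS} J. Marzuola and G. Simpson, Spectral analysis for matrix Hamiltonian operators, \emph{Nonlinearity} 24 (2011).
\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990).
\bibitem{NS} K. Nakanishi and W. Schlag, Global dynamics above the ground state energy for the cubic NLS equation in 3D, \emph{Calc. Var. Partial Differential Equations} 44 (2012).
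\bibitem{Pe} G. Perelman, Asymptotic stability of multi-soliton solutions for nonlinear Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 29 (2004).
\bibitem{RSS1} I. Rodnianski, W. Schlag and A. Soffer, Dispersive analysis of charge transfer models, \emph{Comm. Pure Appl. Math.} 58 (2005).
\bibitem{RSS2} I. Rodnianski, W. Schlag and A. Soffer, Asymptotic stability of $N$-soliton states of NLS, preprint, 2003.
\bibitem{Sch} W. Schlag, Stable manifolds for an orbitally unstable nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 169 (2009).
\bibitem{Tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007).
\bibitem{We} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, \emph{SIAM J. Math. Anal.} 16 (1985).
\bibitem{Ya} K. Yajima, A multi-channel scattering theory for some time dependent Hamiltonians, charge transfer problem, \emph{Comm. Math. Phys.} 75 (1980).
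\end{thebibliography}

\end{document}
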